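# Topological invariance of non-uniform hyperbolicity in holomorphic dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that a topological conjugacy between holomorphic maps, in any dimension, carries hyperbolic measures to hyperbolic measures of the same index. For measures with one positive Lyapunov exponent, we bound the exponent of the image from below in terms of the original one, uniformly over all measures. We conclude that for diffeomorphisms of complex surfaces, and in particular for complex Hénon maps with any Jacobian, uniform hyperbolicity on saddle cycles and the existence of a gap in the Lyapunov spectrum are topological invariants. This extends to dimension two the invariance of these conditions established for rational maps by Przytycki, Rivera-Letelier and Smirnov.

## Contents

1. Introduction
2. Local coordinates
3. Hyperbolic measures
4. Two conformal structures on a disk
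5. The size of the exponent
6. Appendix: Lyapunov charts

# 1. Introduction

1.1. *The invariance problem.* Lyapunov exponents are defined through derivatives, and a topological conjugacy can change them. For smooth maps it can even make them vanish: an Anosov map of the torus can be slowed down near a fixed point without changing its topological class [K]. In one complex variable this does not happen. By [PRS], a rational map has the exponents of all invariant measures on its Julia set bounded away from zero if and only if the same holds for its repelling cycles, and this property is topological. It is known as the Topological Collet-Eckmann condition.

The one-dimensional theory describes non-uniform hyperbolicity by the recurrence of critical points, and controls derivatives by the Koebe Theorem. A Hénon map has no critical points, and the Koebe Theorem fails in several variables. The invariance results available for Hénon maps concern uniform hyperbolicity, or maps joined by a holomorphic family (see §1.6). In this paper we prove the invariance of non-uniform hyperbolicity under arbitrary conjugacies.

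1.2. *Statement of the results.* Let $\Lambda$ be a compact subset of a complex manifold of dimension $d$, and let $f$ be a holomorphic map defined near $\Lambda$ with $f(\Lambda)\subset\Lambda$. Critical points are allowed. Let $(g,\tilde\Lambda)$ be another such system. By a *conjugacy* we mean a homeomorphism $h$ from a neighborhood of $\Lambda$ onto a neighborhood of $\tilde\Lambda$ such that $h(\Lambda)=\tilde\Lambda$ and $h\circ f=g\circ h$ near $\Lambda$. No modulus of continuity is imposed on $h$.

All measures below are ergodic invariant probability measures on $\Lambda$, and $\tilde\mu=h_*\mu$. A measure has $d$ Lyapunov exponents in $[-\infty,\infty)$, counted with complex multiplicity. It is *hyperbolic* if none of them is zero. Its *index* is then the number of positive exponents. The largest and smallest exponents are denoted by $\chi^+$ and $\chi^-$.

INVARIANCE THEOREM. *Let $h$ be a conjugacy between holomorphic systems of any dimension. Then $\mu$ is hyperbolic if and only if $\tilde\mu$ is hyperbolic, and in this case they have the same index.*

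This statement concerns one measure at a time, so it does not prevent a sequence of exponents from tending to zero on one side only. The next result does.

GAP THEOREM. *For any conjugacy $h$ between holomorphic systems there is a function $\omega:(0,\infty)\to(0,\infty)$ such that, for every hyperbolic measure $\mu$ of index one and every $c>0$,*
$$\chi^+(\mu)\ge c\quad\Longrightarrow\quad\chi^+(\tilde\mu)\ge\omega(c).$$

For $d=1$ this gives a direct proof of the invariance of the two conditions of [PRS] mentioned above. For $d=2$, call a measure *$c$-hyperbolic* if $\chi^-\le -c$ and $\chi^+\ge c$. The two conditions now read as follows.

- *Uniform hyperbolicity on saddle cycles*: for some $c>0$, all saddle cycles in $\Lambda$ are $c$-hyperbolic.
- *Lyapunov gap*: for some $c>0$, all measures on $\Lambda$ are $c$-hyperbolic.

They are weaker than uniform hyperbolicity. For instance, they hold for Hénon maps at the first tangency of the horseshoe [CLR].

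SURFACE THEOREM. *Let $d=2$, let $f$ be injective near $\Lambda$, and let $f(\Lambda)=\Lambda$. For any conjugacy $h$ and any $c>0$ there is a $\tilde c>0$ such that $h$ carries $c$-hyperbolic measures to $\tilde c$-hyperbolic measures. Hence uniform hyperbolicity on saddle cycles and the Lyapunov gap are topological invariants.*

This applies to dissipative and conservative Hénon maps, with $\Lambda$ the Julia set $J$ or the closure $J^*$ of the saddle cycles. It also applies to automorphisms of compact complex surfaces.

*Remark.* The conjugacy must be defined on a neighborhood of $\Lambda$. Indeed, $z^2$ and $z^2+1/4$ are conjugate on their Julia sets. See [RT] for the same phenomenon in dimension two.

1.3. *Ingredients of the proofs.* For the Invariance Theorem we close up a long typical orbit and perturb it at the moments when it visits a Pesin set. For $f$, the perturbed closing problem has fixed point index one, and the conjugacy transfers this index to $g$. Since holomorphic fixed points have positive index, the problem for $g$ has a unique solution, which depends holomorphically on the perturbation. The Schwarz Lemma then gives a linear estimate that excludes zero exponents.

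For the Gap Theorem we use unstable disks cut out at a scale independent of the measure. Each of them carries two conformal structures, one from $f$ and one from $g$. The two exponents are the average rates at which the inverse dynamics contracts the two hyperbolic metrics. We show that a definite contraction of the first metric forces a definite contraction of the second. The main point is Lemma 4.1, which compares the two structures without any bound on areas or degrees.

1.4. *Structure of the paper.* Section 2 introduces coordinates along orbits. The Invariance Theorem is proved in Section 3. Section 4 contains the comparison lemma, which involves no dynamics. The Gap and Surface Theorems are proved in Section 5. The Appendix constructs Lyapunov charts for non-invertible maps.

1.5. *Higher index.* The Invariance Theorem holds for every index. The Gap Theorem is proved only for index one, because Section 4 deals with Riemann surfaces. We do not know whether the smallest positive exponent obeys a similar uniform bound in higher index.

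1.6. *Historical notes.* Topological invariance of the Collet-Eckmann condition for S-unimodal maps is due to Nowicki and Przytycki [NP]. The theory for rational maps was developed in [PR] and [PRS]. Bruin and Luzzatto [BL] proved that the sign of the exponent of a measure is a topological invariant for a class of smooth interval maps. For smooth diffeomorphisms, even Hölder conjugacies can destroy hyperbolicity [G].

In two complex variables the closest works are [BD] and [BeD]. Bedford and Dujardin [BD] proved that a Hénon map conjugate to a uniformly hyperbolic one is uniformly hyperbolic, provided it is dissipative or the conjugacy is Hölder. Berger and Dujardin [BeD] showed that hyperbolic measures persist along weakly stable holomorphic families of Hénon maps. To our knowledge, invariance of non-uniform hyperbolicity under general conjugacies was not known in any dimension $d\ge2$.

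Conformal metrics on invariant leaves were used to detect hyperbolicity by Lyubich [L, §2], and for Hénon maps in [BS] and [BD]. Deriving hyperbolicity from bounded solutions of an inhomogeneous linear equation goes back to Perron. Compare its use for Lipschitz shadowing in [PT].

1.7. *Notation and definitions.* $B_r$ is the open ball of radius $r$ about $0$ in $\mathbb C^d$ for the Euclidean norm $\|\cdot\|$. $\mathbb D_s$ is the disk of radius $s$ about $0$ in $\mathbb C$, and $\mathbb D=\mathbb D_1$. Objects associated with $g$ are marked with a tilde.

# 2. Local coordinates

2.1. *Coordinates along orbits.* Let $\Omega$ be the space of two-sided orbits of $f$ in $\Lambda$, with the shift $T$. The conjugacy identifies it with the corresponding space for $g$. A measure $\mu$ lifts to an ergodic $T$-invariant measure $m$ on $\Omega$.

Cover $\Lambda$ and $\tilde\Lambda$ by finitely many charts. For $x\in\Omega$, use translates of these charts centered at the zero coordinate of $x$ and at its $h$-image, chosen in a Borel way. Then $f$, $g$, $h$ are represented by maps $f_x$, $g_x$, $h_x$ fixing $0\in\mathbb C^d$. By compactness, there are constants $r>0$, $L\ge2$ and $\rho\in(0,r/2L)$ with the following properties.

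C1. The maps $f_x$ and $g_x$ are holomorphic on $B_r$, with first and second derivatives bounded by $L$.

C2. The map $h_x$ is a homeomorphism between two open sets containing $B_r$. On $B_r$, all the maps $h_x^{\pm1}$ have a common modulus of continuity.

C3. We have $h_x^{\pm1}(B_{L\rho})\subset B_{r/2L}$, and on $B_\rho$,
$$h_{Tx}\circ f_x=g_x\circ h_x,\qquad h_{Tx}^{-1}\circ g_x=f_x\circ h_x^{-1}.$$

These data do not depend on $\mu$, and they are symmetric in $f$ and $g$. When $x$ is fixed, the subscript $n$ abbreviates $T^nx$.

Put $A_x=Df_x(0)$ and $\tilde A_x=Dg_x(0)$. We use the following form of the Oseledets Theorem [FLQ], [DF]. For almost every $x$ there is a measurable splitting $\mathbb C^d=\bigoplus E_i(x)$ with $A_xE_i(x)\subset E_i(Tx)$ and
$$\tfrac1n\log\|A_x^nv\|\to\chi_i\quad\text{as } n\to+\infty,\qquad v\in E_i(x)\setminus\{0\}.$$
If $\chi_i>-\infty$, then $A_x:E_i(x)\to E_i(Tx)$ is invertible, and the same limit holds as $n\to-\infty$.

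2.2. *Lyapunov charts.* Let $\mu$ be hyperbolic of index $u$, and let $E^u_x$ be the sum of the spaces $E_i(x)$ with $\chi_i>0$. On $\mathbb C^u\times\mathbb C^{d-u}$ we use the norm $|y|=\max(\|y^u\|,\|y^s\|)$. Its closed unit ball is denoted by $P$.

LEMMA 2.1 (Charts). *There are $\kappa\in(0,1)$, $\sigma\in(0,\rho)$ and a measurable family of linear isomorphisms $C_x:\mathbb C^u\times\mathbb C^{d-u}\to\mathbb C^d$ such that, for almost every $x$:*

(i) *$\|C_xy\|\le\sigma|y|$ and $C_x(\mathbb C^u\times0)=E^u_x$;*

(ii) *the map $F_x=C_{Tx}^{-1}\circ f_x\circ C_x$ has linear part $S_x=S^u_x\oplus S^s_x$ with $\|(S_x^u)^{-1}\|\le\kappa$ and $\|S^s_x\|\le\kappa$;*

(iii) *the remainder $R_x=F_x-S_x$ has Lipschitz constant at most $\beta=(1-\kappa)/4$ on $P$.*

The proof is given in the Appendix. Put $\kappa_1=\kappa+\beta<1$. Fix $\ell_0$ so large that $1/(2\ell_0)<\rho$ and the *Pesin set*
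$$X=\{x:\|C_x^{-1}\|\le\ell_0\}$$
has positive measure. We discard an invariant null set, so that every orbit visits $X$ infinitely often in both directions.

If $y_{n-1},y_n,y_{n+1}\in P$ are consecutive points of an orbit of the maps $F_k$, then
$$|y_n|\le\kappa_1\max(|y_{n-1}|,|y_{n+1}|).\tag{2.1}$$
Indeed, $\|y_n^s\|\le\kappa_1|y_{n-1}|$. If instead $|y_n|=\|y_n^u\|$, then $|y_n|\le\kappa(|y_{n+1}|+\beta|y_n|)$, and $\kappa/(1-\kappa\beta)\le\kappa_1$.

For an infinite backward orbit $(y_n)_{n\le0}$ in $P$ it follows that
$$|y_{n-1}|\le\kappa_1|y_n|,\qquad n\le0.\tag{2.2}$$
Otherwise (2.1) would make the norms grow exponentially in the past.

2.3. *Local unstable manifolds.* A *backward orbit over $x$* is a sequence $\mathbf z=(z_n)_{n\le0}$ in $B_r$ with $f_{n-1}(z_{n-1})=z_n$. Sets of backward orbits carry the product topology. Let $W_x$ be the set of those for which $y_n=C_n^{-1}z_n\in\operatorname{int}P$ for all $n\le 0$.

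The set $W_x$ is parametrized by $t=y_0^u$, $\|t\|<1$. Indeed, the orbit equations can be written as
$$y_0^u=t,\qquad y^u_{n-1}=(S^u_{n-1})^{-1}\big(y_n^u-R^u_{n-1}(y_{n-1})\big),\qquad y_n^s=F^s_{n-1}(y_{n-1}).$$
The right-hand sides define a $\kappa_1$-contraction of the space of sequences in $P$, with image in the ball of radius $\max(\|t\|,\kappa_1)$. So there is a unique solution, and its entries are holomorphic in $t$. The derivative of $t\mapsto z_0$ at $t=0$ is the restriction of $C_x$ to $\mathbb C^u\times0$.

Thus $W_x$ is a complex ball of dimension $u$. Let $\tau$ erase the last entry of a backward orbit. This operation is injective, and $\tau:W_{Tx}\to W_x$ is holomorphic.

LEMMA 2.2 (Trapping). *Let $x\in X$. Let $\mathcal C$ be a connected set of backward orbits over $x$ which contains the zero orbit. If all entries of all orbits in $\mathcal C$ have norm less than $1/(2\ell_0)$, then $\mathcal C\subset W_x$.*

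*Proof.* Take $a<0$ with $T^ax\in X$, and consider on $\mathcal C$ the continuous function $\max_{a\le n\le0}|y_n|$. Where it is at most $1$, by (2.1) the maximum is attained at $n=a$ or $n=0$, so it is at most $1/2$. By connectedness, it is at most $1/2$ on all of $\mathcal C$. Now let $a\to-\infty$. □

# 3. Hyperbolic measures

In this section $\mu$ is hyperbolic. Nothing is assumed about $\tilde\mu$.

3.1. *A closing problem.* The following lemma is the only place where the Lyapunov charts of $f$ are applied to the derivative of $g$.

LEMMA 3.1 (Bounded response). *There are a set $Y\subset\Omega$ of positive measure and a constant $K$ with the following property. Let $x\in Y$ and $T^Nx\in Y$, $N\ge1$. Let $\xi_0,\dots,\xi_{N-1}\in\mathbb C^d$, put $\xi_N=\xi_0$, and set*
$$v_{n+1}=\xi_{n+1}-\tilde A_n\xi_n,\qquad 0\le n<N.$$
*If $v_n=0$ whenever $T^nx\notin Y$, then $\max\|\xi_n\|\le K\max\|v_n\|$.*

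*Proof.* Put $Q_x=C_x^{-1}\circ h_x^{-1}$ on $B_r$, and $V_x=h_xC_x(\operatorname{int}P)$. By C1 and C3, we have $g_x(\bar V_x)\subset B_{r/2}$ and
$$Q_{Tx}\circ g_x=F_x\circ Q_x\quad\text{on }\bar V_x.\tag{3.1}$$

The maps $Q_x$, $x\in X$, are uniformly bounded and have a common modulus of continuity. Hence there is an $\varepsilon\in(0,r/2)$ such that
$$|Q_x(w+v)-Q_x(w)|\le\beta\qquad\text{for } x\in X,\ w\in B_{r/2},\ \|v\|<\varepsilon.$$
This family is also totally bounded in the uniform norm. So there is a set $Y\subset X$ of positive measure such that $|Q_x-Q_{x'}|\le\beta$ on $B_r$ for all $x,x'\in Y$.

Fix $x$ and $N$ as in the statement, and read the indices of sequences modulo $N$. Let $\mathcal E$ be the space of sequences $(v_n)$ that vanish whenever $T^nx\notin Y$, with the maximum norm. For $v\in\mathcal E$ with $\|v\|<\varepsilon$, consider on $\mathcal V=V_0\times\dots\times V_{N-1}$ the holomorphic map
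$$\mathbf G_v(w)_{n+1}=g_n(w_n)+v_{n+1},\qquad 0\le n<N.$$
It maps $\bar{\mathcal V}$ into $B_r^N$.

The homeomorphism $\mathbf Q=Q_0\times\dots\times Q_{N-1}$ conjugates $\mathbf G_v$ to a continuous map $\mathbf F_v$ on $P^N$. Let us compare it with the linear map $(\mathbf Sy)_{n+1}=S_ny_n$. By (3.1), the component $\mathbf F_v(y)_{n+1}$ differs from $F_n(y_n)$ by at most $2\beta$. One $\beta$ accounts for $v_{n+1}$, and the other for the replacement of $Q_N$ by $Q_0$ at the last step. Thus, in the maximum norm,
$$|\mathbf F_v(y)-\mathbf Sy|\le3\beta\qquad\text{on }P^N.$$
On the other hand,
$$|y-\mathbf Sy|\ge(1-\kappa)|y|=4\beta|y|.$$
To see this, look at the stable component with index $n$ if $|y|=\|y_n^s\|$, and at the unstable component with index $n+1$ if $|y|=\|y_n^u\|$.

Hence the linear homotopy from $\mathbf S$ to $\mathbf F_v$ has no fixed points on $\partial(P^N)$. The fixed point index of $\mathbf S$ is $1$, since $I-\mathbf S$ is complex linear and invertible. The index is invariant under homotopy and under topological conjugacy [D, Ch. VII, §5]. So $\mathbf G_v$ has no fixed points on $\partial\mathcal V$ and has index $1$ in $\mathcal V$.

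The fixed points of $\mathbf G_v$ form a compact analytic subset of $\mathcal V$, so there are finitely many. Each has a positive index, which equals $1$ exactly when $I-D\mathbf G_v$ is invertible there [GH, Ch. 5]. Therefore there is a single fixed point $w(v)$, and it is nondegenerate.

By the Implicit Function Theorem, $w(v)$ is holomorphic in $v$. It satisfies $w(0)=0$ and $\|w_n(v)\|<r$. The Schwarz Lemma on complex lines through $0\in\mathcal E$ gives $\|Dw(0)\|\le r/\varepsilon$. Finally, $\xi=Dw(0)v$ is the unique cyclic solution of $\xi_{n+1}=\tilde A_n\xi_n+v_{n+1}$. So we can take $K=r/\varepsilon$. □

3.2. *Absence of zero exponents.*

LEMMA 3.2. *The measure $\tilde\mu$ is hyperbolic.*

*Proof.* Assume that it has a zero exponent. Then over a typical point $x$ there is a sequence of nonzero vectors $e_n$, $n\in\mathbb Z$, such that $e_{n+1}=\tilde A_ne_n$ and $\log\|e_n\|=o(|n|)$.

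Define $j(n)$ by $j(0)=0$ and $j(n+1)-j(n)=\mathbf 1_Y(T^{n+1}x)$. By the Ergodic Theorem, $j(n)/n\to m(Y)>0$ as $n\to\pm\infty$. For $\theta\in(0,1)$, put
$$\xi_n=\theta^{|j(n)|}e_n.$$
These vectors tend to $0$ in both directions, so $\Xi=\sup\|\xi_n\|$ is positive and finite. The errors $v_{n+1}=\xi_{n+1}-\tilde A_n\xi_n$ vanish unless $T^{n+1}x\in Y$, and they are bounded by $(\theta^{-1}-1)\Xi$.

Take $a<0<b$ with $T^ax,T^bx\in Y$, and apply Lemma 3.1 to $\xi_a,\dots,\xi_{b-1}$. The closing error $\xi_a-\tilde A_{b-1}\xi_{b-1}$ tends to $0$ as $a\to-\infty$ and $b\to+\infty$. In the limit,
$$\Xi\le K(\theta^{-1}-1)\,\Xi .$$
This is false for $\theta$ close to $1$. □

3.3. *Proof of the Invariance Theorem.* By Lemma 3.2 and symmetry, $\mu$ is hyperbolic if and only if $\tilde\mu$ is. Suppose both are, with indices $u$ and $\tilde u$. Then Section 2 applies to $g$ as well, and provides $\tilde X$, $\tilde\ell_0$ and $\tilde W_x$.

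For a backward orbit of $f$ with entries in $B_\rho$, let
$$\mathbf h(\mathbf z)=(h_n(z_n))_{n\le0}.$$
This is a backward orbit of $g$, and $\mathbf h$ is continuous and injective.

Take $x\in\tilde X$ and a small ball about $0$ in $W_x$. By (2.2), all entries of its orbits are uniformly small. By C2 and Lemma 2.2 for $g$, the map $\mathbf h$ sends this ball into $\tilde W_x$. Invariance of domain gives $u\le\tilde u$. By symmetry, $u=\tilde u$. □

# 4. Two conformal structures on a disk

In this section $\mathcal H$ is a family of injective maps $B_\rho\to B_r$ such that these maps and their inverses have a common modulus of continuity. Suppose that one of them sends a holomorphic disk to a disk that is holomorphic in another parameter. We show that the change of parameter is under control, provided the first disk is not too small.

LEMMA 4.1 (Comparison). *For any $t>0$ and $s\in(0,1)$ there is an $\tilde s<1$ with the following property. Let $\phi:\mathbb D\to B_\rho$ be holomorphic, with*
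$$\phi(0)=0\quad\text{and}\quad\|\phi(\zeta)\|\ge t\ \text{ at some point }\zeta\text{ with }|\zeta|\le s.$$
*Let $h\in\mathcal H$, and let $H$ be a homeomorphism of $\mathbb D$ fixing $0$ such that $h\circ\phi\circ H^{-1}$ is holomorphic. Then $|H(\zeta)|\le\tilde s$.*

*Proof.* Otherwise there are sequences $\phi_k,h_k,H_k,\zeta_k$ as above with $|H_k(\zeta_k)|\to1$. By Montel's Theorem we may assume that $\phi_k\to\phi$ locally uniformly. The limit $\phi$ is not constant.

Fix $s<s_1<s_2<1$ and let $Z=\{s_1\le|\zeta|\le s_2\}$. The annulus $H_k(\operatorname{int}Z)$ separates $0$ and $H_k(\zeta_k)$ from the unit circle. By the Grötzsch inequality [LV, Ch. II, §1], its modulus tends to $0$. It is bounded by Jordan curves, so its uniformization extends to the boundary. Thus there are homeomorphisms
$$\Theta_k:(\mathbb R/l_k\mathbb Z)\times[0,1]\to Z,\qquad l_k\to\infty,$$
such that $H_k\circ\Theta_k$ is conformal in the interior. The maps $\Phi_k=h_k\circ\phi_k\circ\Theta_k$ are continuous, bounded by $r$, and holomorphic in the interior.

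Cut the cylinder into $N_k=\lfloor\sqrt{l_k}\rfloor$ equal rectangles of height $1$ and length $2b_k$. Then $N_k\to\infty$ and $b_k\to\infty$. The map $\Theta_k$ sends their horizontal sides to arcs of $\partial Z$ with disjoint interiors. So for one of the rectangles, both arcs have length at most $4\pi/N_k$. Identify this rectangle with
$$\{\alpha+i\eta:\ |\alpha|\le b_k,\ 0\le\eta\le1\}.$$

The maps $h_k\circ\phi_k$ are equicontinuous on $Z$. Hence there are $p_k,q_k\in B_r$ and $\varepsilon_k\to0$ such that $\Phi_k$ is within $\varepsilon_k$ of $p_k$ on the bottom side and within $\varepsilon_k$ of $q_k$ on the top side. The function
$$\|\Phi_k-(1-\eta)p_k-\eta q_k\|$$
is subharmonic. It is at most $\varepsilon_k$ on the horizontal sides and at most $2r$ on the vertical ones. By the Maximum Principle, it is bounded by the harmonic function
$$\varepsilon_k+2r\,\frac{\cosh\alpha\,\cos(\eta-1/2)}{\cosh b_k\,\cos(1/2)}.$$

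Passing to a subsequence, we get $\Phi_k\to(1-\eta)p+\eta q$ uniformly on the closed rectangle $|\alpha|\le1$. The limit is holomorphic, so $p=q$. In particular, the $\Phi_k$-image of the segment $\{\alpha=0\}$ has diameter tending to $0$.

Let $\gamma_k$ be the $\Theta_k$-image of this segment. It is an arc joining the two boundary circles of $Z$. Since the maps $h_k^{-1}$ have a common modulus of continuity, $\operatorname{diam}\phi_k(\gamma_k)\to0$. So $\phi$ is constant on any Hausdorff limit of the arcs $\gamma_k$. Such a limit meets every circle $|\zeta|=s'$ with $s_1\le s'\le s_2$. By the Identity Theorem, $\phi$ is constant, a contradiction. □

We will combine this lemma with an elementary fact.

LEMMA 4.2. *For any $\tilde s<1$ there is a $\delta>0$ such that $|\varphi'(0)|\le e^{-\delta}$ for every holomorphic map $\varphi:(\mathbb D,0)\to(\mathbb D,0)$ that omits a point of modulus at most $\tilde s$.*

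*Proof.* Otherwise a sequence of such maps converges to a rotation, which contradicts the Hurwitz Theorem. □

# 5. The size of the exponent

Let $\mu$ be hyperbolic of index one. By the Invariance Theorem, so is $\tilde\mu$. Put $\chi=\chi^+(\mu)$ and $\tilde\chi=\chi^+(\tilde\mu)$. We work on an invariant set of full measure where the constructions of Section 2 are valid for both maps. The Lyapunov charts depend on $\mu$, but they will not enter the final constants.

5.1. *Unstable disks at a fixed scale.* For $n\le0$, let $\mathcal L_x^n$ be the set of backward orbits $\mathbf z$ over $x$ with all entries in $B_\rho$ and with $\tau^{|n|}\mathbf z\in W_{T^nx}$. The map $\tau^{|n|}$ identifies it with an open subset of the disk $W_{T^nx}$.

The inclusions $\mathcal L_x^n\subset\mathcal L_x^{n-1}$ are holomorphic and injective, hence open. So the increasing union of these sets is a complex one-dimensional manifold. Let $D_x$ be its connected component containing the zero orbit, with the topology of this manifold.

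Note that $W_x\subset D_x$, since $\sigma<\rho$. All entries $z_n$ are holomorphic functions on $D_x$. Moreover, directly from the definition,

(5.1) *$\tau$ maps $D_{Tx}$ biholomorphically onto the component of $0$ in $\{\mathbf z\in D_x:\|f_x(z_0)\|<\rho\}$.*

LEMMA 5.1 (The second structure). *The topological surface $D_x$ has a second conformal structure, denoted $\tilde D_x$, such that:*

(i) *$\mathbf z\mapsto h_x(z_0)$ is holomorphic on $\tilde D_x$, and its derivative at $0$ has image $\tilde E^u_x$;*

(ii) *$\tau:\tilde D_{Tx}\to\tilde D_x$ is holomorphic.*

*Proof.* Let $O\ni0$ be a relatively compact connected open subset of $D_x$. It lies in some $\mathcal L_x^{n_0}$. By (2.2), for $n\le n_0$ the orbits in $\tau^{|n|}O$ have all entries of norm at most $\sigma\kappa_1^{\,n_0-n}$.

Choose $n$ with $T^nx\in\tilde X$, so negative that the $\mathbf h$-images of these orbits have entries of norm less than $1/(2\tilde\ell_0)$. By Lemma 2.2 for $g$, we obtain a continuous injection
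$$\iota_n=\mathbf h\circ\tau^{|n|}:O\to\tilde W_{T^nx}.$$
It is open by invariance of domain.

We take the maps $\iota_n$ as charts. They are compatible, because $\iota_{n-1}=\tau\circ\iota_n$ and $\tau$ is holomorphic and injective on the disks $\tilde W$. In these charts the map in (ii) is the identity.

The function $h_n(z_n)$ is holomorphic in the chart $\iota_n$, and $h_x(z_0)$ is obtained from it by composition with $g_n,\dots,g_{-1}$. Finally, by continuity $\mathbf h$ maps a neighborhood of $0\in\tilde D_x$ into $\tilde W_x$. It is conformal there, since $\tau^{|n|}\circ\mathbf h=\iota_n$. This proves (i). □

5.2. *Two rates of contraction.* Both $D_x$ and $\tilde D_x$ carry nonconstant bounded holomorphic functions, so they are hyperbolic. Choose holomorphic universal coverings
$$\psi_x:(\mathbb D,0)\to(D_x,0),\qquad\tilde\psi_x:(\mathbb D,0)\to(\tilde D_x,0).$$
The identity of the underlying surface lifts to a homeomorphism $H_x$ of $\mathbb D$ with $H_x(0)=0$ and $\tilde\psi_x\circ H_x=\psi_x$.

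Let $\phi_x:\mathbb D\to B_\rho$ be the zero entry of $\psi_x$. By Lemma 5.1,
$$\tilde\phi_x=h_x\circ\phi_x\circ H_x^{-1}:\mathbb D\to B_r$$
is holomorphic. The map $\tau$ lifts to holomorphic self-maps $\varphi_x$ and $\tilde\varphi_x$ of $(\mathbb D,0)$:
$$\psi_x\circ\varphi_x=\tau\circ\psi_{Tx},\qquad\tilde\psi_x\circ\tilde\varphi_x=\tau\circ\tilde\psi_{Tx}.$$
Define the *contraction rates*
$$a(x)=-\log|\varphi_x'(0)|\ge0,\qquad\tilde a(x)=-\log|\tilde\varphi_x'(0)|\ge0 .$$
We will sum them along a single orbit, so their measurability is not needed.

LEMMA 5.2 (Averages). *For almost every $x$, as $n\to+\infty$ along the moments when $T^{-n}x\in X$,*
$$\sum_{k=1}^na(T^{-k}x)\ge n\chi-o(n),\qquad\sum_{k=1}^n\tilde a(T^{-k}x)\le n\tilde\chi+o(n).$$

*Proof.* Let $b(x)=\|\phi_x'(0)\|$, and let $e_x$ be a unit vector in $E^u_x$. Differentiating $f_x\circ\phi_x\circ\varphi_x=\phi_{Tx}$ at $0$, we obtain
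$$a(x)=\log\|A_xe_x\|+\log b(x)-\log b(Tx).$$
Hence
$$\sum_{k=1}^na(T^{-k}x)=n\chi+o(n)+\log b(T^{-n}x)-\log b(x).$$
The parametrization $\mathbb D\to W_x\subset D_x$ lifts through $\psi_x$. By the Schwarz Lemma, $b(x)\ge1/\|C_x^{-1}\|$. So $b\ge1/\ell_0$ on $X$, which gives the first inequality.

The same identity holds for $g$, with $\tilde b(x)=\|\tilde\phi_x'(0)\|$. Here $0<\tilde b\le r$, by Lemma 5.1 and the Schwarz Lemma. This gives the second inequality. □

LEMMA 5.3 (Transfer of contraction). *We have $a(x)\le\log L$. Moreover, for any $c>0$ there is a $\delta(c)>0$, independent of $\mu$ and $x$, such that*
$$a(x)\ge c/2\quad\Longrightarrow\quad\tilde a(x)\ge\delta(c).$$

*Proof.* Let $s\le1$ be the largest radius such that $\|f_x\circ\phi_x\|<\rho$ on $\mathbb D_s$. Since $\|\phi_x(\zeta)\|\le\rho|\zeta|$, we have $s\ge1/L$.

By (5.1), $\psi_x(\mathbb D_s)\subset\tau(D_{Tx})$. So $\tau^{-1}\circ\psi_x$ lifts through $\psi_{Tx}$ to a holomorphic map $\lambda:(\mathbb D_s,0)\to(\mathbb D,0)$, and $\varphi_x\circ\lambda=\mathrm{id}$. As $|\lambda'(0)|\le1/s$, we get
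$$a(x)\le\log(1/s)\le\log L.$$

Now let $a(x)\ge c/2$. Then $s\le e^{-c/2}<1$, so there is a point $\zeta$ with $|\zeta|=s$ and $\|f_x(\phi_x(\zeta))\|=\rho$. This has two consequences.

First, $\|\phi_x(\zeta)\|\ge\rho/L$. Apply Lemma 4.1 with $t=\rho/L$, with the radius $e^{-c/2}$, and with the family $\mathcal H=\{h_x|B_\rho\}_{x\in\Omega}$. It gives $|H_x(\zeta)|\le\tilde s$, where $\tilde s<1$ depends only on $c$ and on the data of §2.1.

Second, by (5.1), the point $\psi_x(\zeta)=\tilde\psi_x(H_x(\zeta))$ does not belong to $\tau(D_{Tx})$. Hence $\tilde\varphi_x$ omits $H_x(\zeta)$.

Lemma 4.2 completes the proof. □

5.3. *Proof of the Gap Theorem.* Let $\chi\ge c$. Take $x$ and $n$ as in Lemma 5.2, and let $N_n$ be the number of $k\in[1,n]$ with $a(T^{-k}x)\ge c/2$. Since $a\le\log L$,
$$nc-o(n)\le\sum_{k=1}^na(T^{-k}x)\le\frac{nc}2+N_n\log L.$$
So $N_n\ge nc/(2\log L)-o(n)$. Since $\tilde a\ge0$, Lemmas 5.3 and 5.2 give
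$$\delta(c)N_n\le\sum_{k=1}^n\tilde a(T^{-k}x)\le n\tilde\chi+o(n).$$
Therefore
$$\tilde\chi\ge\omega(c):=\frac{c\,\delta(c)}{2\log L},$$
and the right-hand side does not depend on $\mu$. □

5.4. *Proof of the Surface Theorem.* The map $g$ is injective near $\tilde\Lambda$, so both $f$ and $g$ have holomorphic inverses there, and $h$ conjugates these inverses. A $c$-hyperbolic measure has index one for both $f$ and $f^{-1}$. Applying the Gap Theorem to these two maps gives the first assertion.

The map $h_*$ is a bijection between ergodic measures, and by the Invariance Theorem it restricts to a bijection between saddle cycles. So each of the two conditions passes from $f$ to $g$. By symmetry, it also passes from $g$ to $f$. □

# 6. Appendix: Lyapunov charts

Lemma 2.1 is standard for diffeomorphisms; see the Supplement to [KH]. We check that the construction survives critical points and the exponent $-\infty$.

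*Proof of Lemma* 2.1. Let $E_x^s$ be the sum of the Oseledets spaces with negative exponents, and let $\Pi^u_x$, $\Pi_x^s$ be the projections of the splitting $E^u_x\oplus E^s_x$. Choose $\gamma>0$ with $|\chi_i|>\gamma$ for all $i$. On $E^u_x$ and $E^s_x$ respectively, define Hermitian norms by
$$\|v\|_{x,u}^2=\sum_{n\ge0}e^{2\gamma n}\|A_x^{-n}v\|^2,\qquad\|v\|_{x,s}^2=\sum_{n\ge0}e^{2\gamma n}\|A_x^nv\|^2 .$$
In these norms, $A_x$ expands $E^u$ and contracts $E^s$ by a factor of at least $e^\gamma$. Put
$$|v|_x=\max(\|\Pi_x^uv\|_{x,u},\|\Pi^s_xv\|_{x,s}),\qquad\ell(x)=\sup_{\|v\|=1}|v|_x .$$
Then $\|v\|\le2|v|_x$, and so $\ell\ge1/2$.

The projections commute with the cocycle. Hence for $\|v\|=1$,
$$\|\Pi^u_xv\|_{x,u}\le\|\Pi^u_{Tx}A_xv\|_{Tx,u}\le L\ell(Tx),$$
$$\|\Pi^s_xv\|_{x,s}^2=\|\Pi_x^sv\|^2+e^{2\gamma}\|\Pi^s_{Tx}A_xv\|^2_{Tx,s}\le(1+L\ell(Tx))^2+e^{2\gamma}L^2\ell(Tx)^2 .$$
Thus $\log\ell-\log\ell\circ T$ is bounded from above. Its Birkhoff averages converge to its integral, which must be $0$ by recurrence. So this function is integrable, and $\log\ell(T^nx)=o(|n|)$ as $n\to\pm\infty$. Consequently
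$$\ell^*(x)=\sup_{n\in\mathbb Z}e^{-\gamma|n|/2}\ell(T^nx)$$
is finite and changes by a factor of at most $e^{\gamma/2}$ under $T$.

Choose measurable linear isometries $I_x:(\mathbb C^u\times\mathbb C^{d-u},|\cdot|)\to(\mathbb C^d,|\cdot|_x)$ respecting the splittings, and put
$$C_x=\frac{\sigma}{4\ell^*(x)}\,I_x .$$
Then (i) holds, and (ii) holds with $\kappa=e^{-\gamma/2}$. Furthermore,
$$\|C_x\|\le\frac{\sigma}{2\ell^*(x)},\qquad\|C_{Tx}^{-1}\|\le\frac{4\ell^*(Tx)^2}{\sigma}.$$
By C1, on $P$ we have
$$\|DR_x\|\le L\,\|C_{Tx}^{-1}\|\,\|C_x\|^2\le Le^\gamma\sigma .$$
So (iii) holds when $\sigma$ is small. □
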